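\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemm}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem*{defi*}{Definition}
\newtheorem{ques}[theorem]{Question}
\newtheorem{rema}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Pl}{\mathcal{P}}
\newcommand{\Pb}{\overline{\mathcal{P}}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\col}{\operatorname{col}}

\begin{document}
\title[Volumes of complements of periodic orbits]{Rectangles in the bifoliated plane and volumes of complements of periodic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
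We bound from below the simplicial volume of the complement of finitely many periodic orbits of a transitive pseudo-Anosov flow. More precisely, we show that it is at least one quarter of the number of orbits of certain rectangles of the bifoliated plane, called hinges. We deduce that, for any transitive Anosov flow on a closed orientable $3$-manifold, the complement of a typical periodic orbit has hyperbolic volume comparable to the period. This determines the order of growth of the volume associated to a random closed geodesic on a closed hyperbolic surface. We also obtain a lower bound for the volume of any fibered hyperbolic $3$-manifold in terms of its veering triangulation, with a constant that does not depend on the fiber.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{General setting}
A closed geodesic on a hyperbolic surface $S$ is a periodic orbit $\gamma$ of the geodesic flow, hence a knot in $T^1S$. When the geodesic fills $S$, the complement of this knot is hyperbolic \cite{FH}, and one would like to compare its volume with the length $\ell(\gamma)$. The same problem makes sense for the periodic orbits of any Anosov flow in dimension 3.

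Three kinds of results are available:
\begin{enumerate}
\item \emph{Upper bounds.} For geodesic flows, Bergeron, Pinsky and Silberman \cite{BePS} prove that the volume is at most linear in $\ell(\gamma)$. Experiments on the modular surface \cite{BrPS} point to linear growth.
\item \emph{Lower bounds obtained by cutting along essential surfaces.} Using \cite{AST}, Rodr\'iguez-Migueles \cite{RM} bounds the volume from below by counting homotopy classes of arcs of the geodesic in pairs of pants. He also gives arbitrarily long geodesics with bounded volume, so linear growth can only be expected for typical geodesics. Cremaschi, Krifka, Mart\'inez-Granado and Vargas Pallete \cite{CKMV} deduce for random geodesics a lower bound by a power of the length, with an exponent smaller than $1$. This is the best bound known to us in the typical case.
\item \emph{Lower bounds for fibered manifolds.} The estimates of Brock \cite{Brock} and of Futer and Schleimer \cite{FS} have constants that depend on the fiber. They are ill suited to our problem, since removing a long orbit adds many punctures to the fiber. For once-punctured torus bundles, Gu\'eritaud \cite{Gu1} proves that the volume is at least $v_3t$, where $v_3\approx1.015$ is the volume of the regular ideal tetrahedron and $t$ is the number of hinge tetrahedra of the monodromy triangulation. Agol's veering triangulations \cite{Agol} generalize this triangulation to all pseudo-Anosov maps. They carry angle structures \cite{HRST,FG}, but they need not be geometric, and Gu\'eritaud's argument does not extend.
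\end{enumerate}
These results leave two questions open.

\begin{ques}\label{q.linear}
Does the volume of the complement of a typical closed geodesic, or of a typical periodic orbit of an Anosov flow, grow linearly with its length?
\end{ques}

\begin{ques}\label{q.veering}
Does the veering triangulation of a pseudo-Anosov map bound the volume of its mapping torus from below, with a constant independent of the fiber?
\end{ques}

We will answer both questions positively. Our starting point is the approach that Iakovoglou \cite{Ia} developed for classifying Anosov flows. Given a finite set $\Gamma$ of periodic orbits, he considers the \emph{bifoliated plane up to surgeries on $\Gamma$}, in which each lift of $\Gamma$ becomes a singularity with infinitely many prongs. He then recovers the complement of $\Gamma$ from the combinatorics of an invariant family of rectangles in that plane. We will show that such rectangles also carry quantitative information about the volume.

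\subsection{Hinges and volume}
Let $\Phi$ be a transitive Anosov or pseudo-Anosov flow on a closed, connected, oriented $3$-manifold $M$. Let $\Pl$ be its bifoliated plane, with the stable leaves drawn vertically. Fix a finite, possibly empty, set $\Gamma$ of periodic orbits. A point of $\Pl$ is \emph{marked} if it is a lift of an orbit of $\Gamma$ or of a singular orbit.

\begin{defi*}
A \emph{hinge} is a rectangle with no marked point in its interior that can be identified with $[0,3]^2$, respecting the foliations, in such a way that the four points
$$w=(0,1),\qquad n=(1,3),\qquad s=(2,0),\qquad e=(3,2)$$
are marked. We denote by $t(\Phi,\Gamma)$ the number of $\pi_1(M)$-orbits of hinges.
\end{defi*}

When the marked points define a veering triangulation, the hinges correspond to its hinge tetrahedra, also called toggles. We write $\|M-\Gamma\|$ for the simplicial volume of the exterior of $\Gamma$ relative to its boundary.

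\begin{thmA}
For any $\Phi$ and $\Gamma$ as above, $t(\Phi,\Gamma)\leq 4\,\|M-\Gamma\|$.
\end{thmA}

The figure-eight knot complement has two orbits of hinges and simplicial volume $2$, so the best constant lies between $1$ and $4$. Theorem A answers Question \ref{q.veering}, for closed fibers as well as punctured ones:

\begin{thmB}
Let $f$ be an orientation preserving pseudo-Anosov homeomorphism of an oriented surface of finite type, and let $M_f$ be its mapping torus. Let $t(f)$ be the number of hinge tetrahedra in the veering triangulation of $M_f$ minus its singular orbits. Then
$$\vol(M_f)\geq \frac{v_3}{4}\,t(f).$$
\end{thmB}

Hinges can be detected in the word that codes a periodic orbit in a Markov partition. Counting them gives our main result, which answers Question \ref{q.linear}.

\begin{thmC}
Let $\Phi$ be a smooth transitive Anosov flow on a closed orientable $3$-manifold $M$. There exist $K,\kappa>0$ such that the following holds for all large $T$. Among the primitive periodic orbits $\gamma$ of period $\ell(\gamma)\leq T$, all but a proportion at most $\exp(-\kappa T/\log^2T)$ have a hyperbolic complement satisfying
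$$K^{-1}\ell(\gamma)\leq \vol(M-\gamma)\leq K\ell(\gamma).$$
\end{thmC}

\begin{thmD}
Let $S$ be a closed orientable surface of negative curvature. The conclusion of Theorem C holds for the canonical lifts of the primitive closed geodesics of $S$, both in the unit tangent bundle and in the projective tangent bundle.
\end{thmD}

We do not determine whether $\vol(M-\gamma)/\ell(\gamma)$ has a limit.

To prove Theorem A, we attach to each hinge a coloring of the plane by four colors, hence a $3$-cocycle, and we show that the sum of these cocycles is bounded by $8$. Bounding volume by a bounded cocycle is Gromov's method \cite{Gromov}, and summing the translates of a local cochain goes back to Brooks \cite{Brooks}. Our colorings use only the stable foliation, a choice suggested by the aligned chains on trees of Bucher and Monod \cite{BuM}. To evaluate the cocycle we use the triangulations of Agol and Gu\'eritaud.

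\subsection{Structure of the paper}
In Section \ref{s.prelim}, we recall the bifoliated plane up to surgeries, veering triangulations and simplicial volume.

In Section \ref{s.cocycle}, we define the cocycle of a hinge and evaluate it.

In Section \ref{s.compare}, we show that boundedly many of these cocycles are non-zero on any given quadruple. Theorems A and B follow in Section \ref{s.AB}.

In Section \ref{s.typical}, we count the hinges of a typical periodic orbit. Theorems C and D follow in Section \ref{s.CD}.

\section{Preliminaries}\label{s.prelim}
We refer to \cite{BaM} for pseudo-Anosov flows and their bifoliated planes. Until the end of Section \ref{s.compare}, we fix $M$, $\Phi$ and $\Gamma$ as in Theorem A and we set $G=\pi_1(M-\Gamma)$.

\subsection{The bifoliated plane up to surgeries}
Remove the lifts of $\Gamma$ from $\Pl$, take the universal cover, and add one point for each lift of a puncture. The resulting space $\Pb$ is the bifoliated plane up to surgeries on $\Gamma$. This construction is given in \cite[Section 6]{Ia} for Anosov flows, and it is the same in the presence of singular orbits.

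The space $\Pb$ is a branched cover of $\Pl$, with infinite index over the lifts of $\Gamma$. It inherits two foliations, an orientation and a set of marked points, all preserved by a natural action of $G$. The group $G$ is torsion-free, since $M-\Gamma$ is aspherical.

The stable leaf $F_v$ of a marked point $v$ is the union of all the stable \emph{prongs} of $v$, that is, of the closed half-leaves starting at $v$. The components of $\Pb-F_v$ are the \emph{sectors} of $v$. A leaf is \emph{regular} if it contains no marked point; all but countably many leaves are regular. A \emph{rectangle} is an embedded square whose vertical segments lie in stable leaves and whose horizontal segments lie in unstable leaves. Rectangles of $\Pb$ project homeomorphically to $\Pl$, and this identifies the $G$-orbits of hinges of $\Pb$ with the $\pi_1(M)$-orbits of hinges of $\Pl$.

The following properties are classical in $\Pl$, except that a lift of $\Gamma$ may have only two stable prongs there. They are inherited by the branched cover.

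\begin{prop}\label{p.plane}
In $\Pb$:
\begin{enumerate}
\item A leaf contains at most one periodic point. A rectangle contains finitely many lifts of any periodic orbit.
\item A regular leaf has two complementary components, and a segment of the other foliation that crosses it passes from one to the other.
\item A marked point has at least three stable prongs. Its sectors correspond to the pairs of consecutive prongs, which form their frontiers. In particular, two distinct sectors have at most one prong in common.
\item A regular unstable leaf meets a stable leaf at most once.
\item Two rectangles whose interiors meet have common coordinates, obtained by taking two regular leaves through a common interior point as axes.
\end{enumerate}
\end{prop}

The last assertion of (3) is the reason for working in $\Pb$ rather than in $\Pl$. It will be used through the following lemma.

\begin{lemm}\label{l.cut}
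Let $F$ be a stable leaf and $Q$ a rectangle that meets two distinct components $U,U'$ of $\Pb-F$. Then $F\cap Q$ is a single vertical segment, and the two components of $Q-F$ lie in $U$ and $U'$. If $F$ contains a marked point, then $U$ and $U'$ have a unique common prong, which contains $F\cap Q$.
\end{lemm}
\begin{proof}
The set $F\cap Q$ is a union of vertical segments and it disconnects $Q$. By Proposition \ref{p.plane}(4) there is only one such segment. It lies in the frontier of both $U$ and $U'$, and Proposition \ref{p.plane}(3) gives the last assertion.
\end{proof}

\subsection{Maximal rectangles and veering triangulations}\label{ss.veering}
A \emph{perfect fit rectangle} is a properly embedded, trivially bifoliated copy of a square minus one corner in $\Pl$. A non-empty finite set $\Gamma'$ of periodic orbits \emph{kills the perfect fits} if every perfect fit rectangle contains a lift of $\Gamma'$ in its interior. Such sets exist because $\Phi$ is transitive \cite{Tsang}. We fix one that contains $\Gamma$ and the singular orbits, and we denote by $V$ the set of its lifts in $\Pb$. The additional points of $V$ are not considered marked.

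A rectangle of $\Pb$ is \emph{maximal} if it has no point of $V$ in its interior and has a point of $V$ in the interior of each side. These four points are its \emph{vertices}. Let $\mathcal{Q}$ be the set of maximal rectangles.

\begin{theorem}[Agol--Gu\'eritaud; see \cite{Gu2} and {\cite[Sections 4 and 5]{LMT}}]\label{t.AG}
Every rectangle with no point of $V$ in its interior lies in a maximal rectangle. The manifold $M-\Gamma'$ has a finite veering ideal triangulation. The lifts of its tetrahedra to the universal cover of $M-\Gamma$ are in $G$-equivariant bijection with $\mathcal{Q}$, and their ideal vertices correspond to the vertices of the rectangles.
\end{theorem}

This is usually stated in the plane branched over all of $\Gamma'$. The form above follows by taking the quotient by the kernel of $\pi_1(M-\Gamma')\to G$. In particular $G$ acts freely on $\mathcal{Q}$. The tetrahedra are coherently oriented by listing their vertices in the order
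\begin{equation}\label{eq.order}
(\text{left},\ \text{top},\ \text{bottom},\ \text{right})
\end{equation}
in positively oriented coordinates. A manifold with a veering triangulation is hyperbolic \cite{HRST}.

\subsection{Simplicial volume}
A complete hyperbolic $3$-manifold of finite volume has volume equal to $v_3$ times its simplicial volume, and Dehn filling does not increase simplicial volume \cite[Chapter 6]{Thurston}.

By a \emph{cocycle} we mean an alternating function $c:\Pb^{\,4}\to\mathbb{R}$ satisfying $\sum_{i=0}^4(-1)^ic(x_0,\dots,\widehat{x_i},\dots,x_4)=0$. For $Q\in\mathcal{Q}$, we write $c(Q)$ for the value of $c$ on the vertices of $Q$ taken in the order \eqref{eq.order}.

\begin{lemm}\label{l.duality}
Every bounded $G$-invariant cocycle $c$ satisfies
$$\Big|\sum_{Q\in\mathcal{Q}/G}c(Q)\Big|\leq \sup|c|\cdot\|M-\Gamma\|.$$
\end{lemm}
\begin{proof}
The exterior $X$ of $\Gamma$ is the union of the truncated tetrahedra of Theorem \ref{t.AG} and of one solid torus around each orbit of $\Gamma'-\Gamma$. In the universal cover $\widetilde X$, the boundary components and the lifted solid tori correspond equivariantly to the points of $V$. Choose an equivariant map $\psi:\widetilde X\to V$, not required to be continuous, as follows. It sends each of these sets to its point of $V$. It sends any other point to a vertex of the smallest ideal simplex containing it.

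Given a singular $3$-simplex of $X$, lift it and apply $c$ to the images by $\psi$ of its vertices. This defines a singular cocycle that is bounded by $\sup|c|$ and vanishes on $\partial X$. Its value on the fundamental class is therefore at most $\sup|c|\cdot\|M-\Gamma\|$ in absolute value.

To compute this value, use a triangulation of $X$ that refines the above decomposition. The solid tori contribute zero. On the truncated tetrahedron of $Q$, the map $\psi$ induces a simplicial map to the abstract simplex spanned by the vertices of $Q$. It collapses the four truncation triangles to the corresponding vertices, and it sends each long edge and each hexagonal face into the corresponding edge or face. Such a map has degree one. Hence this tetrahedron contributes $c(Q)$, up to a sign independent of $Q$.
\end{proof}

\section{The cocycle associated to a hinge}\label{s.cocycle}
In this section we associate a cocycle to a hinge, and we show that its sum over all maximal rectangles is $\pm1$.

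\begin{defi}
A \emph{pointed hinge} $\sigma$ is a hinge $R\subset\Pb$ together with a choice of one of its two stable sides.
\end{defi}

We always identify $R$ with $[0,3]^2$ so that the chosen side is on the left and the marked points are $w=(0,1)$, $n=(1,3)$, $s=(2,0)$ and $e=(3,2)$. This is possible for either side, because the configuration is invariant under a half turn. It is not invariant under a reflection, so the upward direction is determined by $\sigma$. The \emph{sign} $\epsilon(\sigma)\in\{\pm1\}$ records whether these coordinates are positively oriented.

Let $\alpha_w$ be the stable prong of $w$ that goes down the left side of $R$. Let $\alpha_n$ and $\alpha_s$ be the stable prongs of $n$ and $s$ that cross $R$. Consider the following three sectors:
\begin{itemize}
\item $A$, the sector of $w$ that is bounded by $\alpha_w$ and disjoint from $R$;
\item $B$, the sector of $n$ that contains $w$;
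\item $C$, the sector of $s$ that contains $e$.
\end{itemize}
Thus $A$ lies to the left of $\alpha_w$, $B$ to the left of $\alpha_n$, and $C$ to the right of $\alpha_s$. The leaf $F_n$ lies in a sector of $w$ other than $A$, and in a sector of $s$ other than $C$. The connected sets $A\cup F_w$ and $C\cup F_s$ are therefore disjoint from $F_n$. The first lies in $B$, and the second lies in the sector of $n$ to the right of $\alpha_n$.

\begin{defi}
The \emph{color} $\col_\sigma(x)$ of a point $x\in\Pb$ is
$$0 \text{ on } A,\qquad 1 \text{ on } B-A,\qquad 2 \text{ on } \Pb-(B\cup C),\qquad 3\text{ on } C.$$
If $x_0,\dots,x_3$ have four different colors, we let $c_\sigma(x_0,\dots,x_3)$ be the signature of the permutation $i\mapsto\col_\sigma(x_i)$. Otherwise we let it be $0$.
\end{defi}

The function $c_\sigma$ is a cocycle. Indeed, its coboundary is an alternating function of five colors, two of which are always equal.

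\begin{prop}\label{p.degree}
Only finitely many $Q\in\mathcal{Q}$ satisfy $c_\sigma(Q)\neq0$, and
$$\sum_{Q\in\mathcal{Q}}c_\sigma(Q)=\epsilon(\sigma).$$
\end{prop}
\begin{proof}
Let $E=[0,2]\times[0,1]\subset R$ be the rectangle with opposite corners $w$ and $s$. Its points have color $1$ or $2$. List the points of $V\cap E$ from top to bottom as $w=y_0,y_1,\dots,y_m=s$. By Proposition \ref{p.plane}(1), their heights are distinct, and $w$ and $s$ are the only ones on the stable sides of $E$. For $0\leq i<m$, let $E_i$ be the horizontal strip of $E$ between $y_i$ and $y_{i+1}$.

\smallskip
\textit{Each strip gives one maximal rectangle.}
The strip $E_i$ can be extended slightly into $A$ and into $C$ without acquiring a point of $V$ in its interior. By Theorem \ref{t.AG}, this extension lies in a maximal rectangle $Q_i$. The top and bottom vertices of $Q_i$ must be $y_i$ and $y_{i+1}$. The rectangle $Q_i$ is unique: if there were two, a vertex of one would be interior to the other.

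In the coordinates of $\sigma$, the left, top, bottom and right vertices of $Q_i$ have colors $0$, $\col_\sigma(y_i)$, $\col_\sigma(y_{i+1})$ and $3$. Hence
$$c_\sigma(Q_i)=\epsilon(\sigma)\big(\col_\sigma(y_{i+1})-\col_\sigma(y_i)\big).$$
Since $w$ has color $1$ and $s$ has color $2$, these numbers add up to $\epsilon(\sigma)$.

\smallskip
\textit{No other maximal rectangle contributes.}
Suppose that $c_\sigma(Q)\neq0$. Then $Q$ meets both $A$ and $C$. By Lemma \ref{l.cut}, the prongs $\alpha_w$ and $\alpha_s$ cut $Q$ into three parts, and the two outer parts lie in $A$ and in $C$. So the top and bottom vertices of $Q$ have colors $1$ and $2$ in some order, and they belong to the closed middle part.

Let $H$ be a regular unstable leaf through the interior of $Q$. It meets $\alpha_w$ and $\alpha_s$. If $H$ were disjoint from $R$, it would meet $\alpha_w$ beyond the bottom of $R$ and $\alpha_s$ beyond the top of $R$. This is impossible, because any regular unstable leaf through the interior of $E$ separates these two points. Therefore $H$ contains a horizontal segment of $R$. As $H$ meets $F_w$ only once, this segment starts on $\alpha_w$, so it crosses $E$.

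It follows that the middle part of $Q$ is a horizontal strip of $E$. Its top and bottom sides contain points of $V$ and its interior does not. It is thus one of the $E_i$, and $Q=Q_i$.
\end{proof}

\section{Comparing hinges}\label{s.compare}
Our goal in this section is to bound the sum of the cocycles $\epsilon(\sigma)c_\sigma$. The main step is that a pointed hinge is determined by its sign and by one point of each color.

Fix $x_0,x_3\in\Pb$, and let $\mathcal{I}$ be the set of stable leaves $F$ such that $x_0$ and $x_3$ lie in different components of $\Pb-F$. Denote these components by $F^-\ni x_0$ and $F^+\ni x_3$.

Let $F\neq F'$ be two leaves of $\mathcal{I}$, and let $U$ be the component of $\Pb-F$ that contains $F'$. The set $\Pb-U$ is connected and disjoint from $F'$, so it cannot contain both $x_0$ and $x_3$. Hence $U=F^+$ or $U=F^-$. We write $F<F'$ in the first case. In the second case $\Pb-F^-\subset F'^+$, so that $F'<F$. This defines a total order on $\mathcal{I}$, and
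\begin{equation}\label{eq.nested}
F<F'\quad\Longrightarrow\quad \Pb-F^+\subset F'^-.
\end{equation}

Fix also a sign $\epsilon$. Let $v$ be a marked point such that $F_v\in\mathcal{I}$ and such that $F_v^-$ and $F_v^+$ have a common prong. This prong is unique. It has a well defined upward direction, namely the one seen in coordinates of sign $\epsilon$ in which $F_v^-$ is on the left. We call $v$ \emph{high} if this direction points towards $v$, and \emph{low} otherwise.

\begin{rema}\label{r.high}
Suppose that a pointed hinge of sign $\epsilon$ gives color $0$ to $x_0$ and color $3$ to $x_3$. Then $F_w<F_n<F_s$ in $\mathcal{I}$, and
$$A=F_w^-,\qquad B=F_n^-,\qquad C=F_s^+.$$
For $v\in\{w,n,s\}$, the common prong of $F_v^-$ and $F_v^+$ is $\alpha_v$. The points $w$ and $n$ are high and $s$ is low.
\end{rema}

\begin{prop}\label{p.unique}
Let $\sigma,\sigma'$ be pointed hinges of the same sign. If there are points $x_0,\dots,x_3$ such that $\col_\sigma(x_i)=\col_{\sigma'}(x_i)=i$ for every $i$, then $\sigma=\sigma'$.
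\end{prop}
\begin{proof}
We use primes for the objects associated to $\sigma'$. Remark \ref{r.high} applies to both hinges.

\smallskip
\textit{The leaf $F_n$ crosses $R'$.}
If $F_n\leq F_{w'}$, then $B\subset A'$ by \eqref{eq.nested}, whereas $x_1\in B-A'$. If $F_{s'}<F_n$, then $\Pb-C'\subset B$, whereas $x_2$ belongs neither to $C'$ nor to $B$. Finally $F_n\neq F_{s'}$, because $n$ is high and $s'$ is low. Together with the symmetric argument, this gives
\begin{equation}\label{eq.cross}
F_{w'}<F_n<F_{s'}\qquad\text{and}\qquad F_w<F_{n'}<F_s.
\end{equation}
By Lemma \ref{l.cut}, the prong $\alpha_n$ cuts $R'$ along a vertical segment. Since $n$ is high, going up this segment in $R'$ means moving towards $n$.

\smallskip
\textit{The points $w$ and $w'$ coincide.}
Suppose not. By symmetry we may assume that $F_w<F_{w'}<F_n$. By Lemma \ref{l.cut}, the prong $\alpha_{w'}$ then cuts $R$ along a vertical segment.

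Moving along $\alpha_n$ towards $n$, choose successively three regular unstable leaves that cross it:
\begin{itemize}
\item $H_1$, which crosses $R'$ below $w'$;
\item $H_2$, which crosses the interior of $R'$ above $w'$;
\item $H_3$, close enough to $n$ to cross $R$.
\end{itemize}
Both $H_1$ and $H_3$ meet $\alpha_{w'}$. The leaf $H_2$ separates them, so it also meets $\alpha_{w'}$. But $H_2$ meets the left side of $R'$ above $w'$, which lies on a different prong of $w'$. Thus $H_2$ meets $F_{w'}$ twice, contradicting Proposition \ref{p.plane}(4).

\smallskip
\textit{The rectangles $R$ and $R'$ coincide.}
We now have $w=w'$ and $\alpha_w=\alpha_{w'}$. Both rectangles contain a neighbourhood of $w$ in the closure of $F_w^+$. They therefore have common coordinates, in which their left sides lie on the same vertical line and their upward directions agree.

By \eqref{eq.cross}, if $n$ were lower than $n'$ it would be interior to $R'$, and vice versa. So $n$ and $n'$ lie on the same unstable leaf, and $n=n'$. The heights of $e$ and $e'$ lie strictly between those of $w$ and $n$. If one of these two points were further left than the other, it would be interior to the other rectangle. Hence $e=e'$. The two rectangles now have the same width, and if one of $s,s'$ were higher than the other it would be interior to the other rectangle. Hence $s=s'$ and $\sigma=\sigma'$.
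\end{proof}

\begin{prop}\label{p.bounded}
Let $\mathcal{S}$ be any set of pointed hinges. On any quadruple of points, the sum $\sum_{\sigma\in\mathcal{S}}\epsilon(\sigma)c_\sigma$ has at most $16$ non-zero terms and has absolute value at most $8$.
\end{prop}
\begin{proof}
We first check that two sectors $B,B'$ never cross. By this we mean that one of the sets $B$, $\Pb-B$ is disjoint from one of the sets $B'$, $\Pb-B'$. This is clear for two sectors of the same point. Otherwise, let $F,F'$ be the two stable leaves involved. Let $U$ be the component of $\Pb-F$ containing $F'$, and $U'$ the component of $\Pb-F'$ containing $F$. The sets $\Pb-U$ and $\Pb-U'$ are disjoint. The first contains $B$ or its complement, and the second contains $B'$ or its complement.

Now fix four points. If $c_\sigma$ does not vanish on them, then the sector $B$ of $\sigma$ divides them into two pairs. As sectors do not cross, this partition is the same for all such $\sigma$. There are $8$ bijective colorings of the four points in which one of the two pairs receives the colors $0$ and $1$. By Proposition \ref{p.unique}, each of them is induced by at most one pointed hinge of each sign. If both signs occur, the two terms cancel.
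\end{proof}

\section{Proof of Theorems A and B}\label{s.AB}

\begin{proof}[Proof of Theorem A]
Choose a finite number $t$ of distinct $G$-orbits of hinges in $\Pb$. Let $\mathcal{S}$ be the set of the corresponding pointed hinges. By Proposition \ref{p.bounded},
$$c=\sum_{\sigma\in\mathcal{S}}\epsilon(\sigma)c_\sigma$$
is a cocycle with $\sup|c|\leq8$. It is $G$-invariant, because $G$ preserves the orientation of $\Pb$.

By Proposition \ref{p.degree}, the set of $Q\in\mathcal{Q}$ with $c_\sigma(Q)\neq0$ is finite and non-empty. The stabilizer of $\sigma$ acts freely on this set, so it is finite. The stabilizer of the underlying hinge is then finite too, hence trivial. Thus $G$ acts freely on $\mathcal{S}$, with $2t$ orbits. Summing in two ways over the orbits of pairs $(\sigma,Q)$, we obtain
$$\sum_{Q\in\mathcal{Q}/G}c(Q)=\sum_{\sigma\in\mathcal{S}/G}\epsilon(\sigma)\sum_{Q\in\mathcal{Q}}c_\sigma(Q)=2t.$$
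Lemma \ref{l.duality} gives $2t\leq8\,\|M-\Gamma\|$.
\end{proof}

\begin{proof}[Proof of Theorem B]
If the surface is closed, take for $\Phi$ the suspension of $f$ and take $\Gamma=\emptyset$. Otherwise, fill each cusp of $M_f$ along a slope that meets the closed curves traced by the stable prongs at least twice. Fried's construction \cite{Fried} gives a transitive pseudo-Anosov flow $\Phi$ on the filled manifold $M$, and we let $\Gamma$ be the set of cores.

In both cases $M-\Gamma=M_f$, and $\Pb$ is the universal cover of the surface with its punctures added. By \cite{Gu2}, the tetrahedra of Agol's triangulation correspond to the $G$-orbits of rectangles having a marked point in the interior of each side. A tetrahedron is a hinge when the diagonal joining the left and right vertices and the diagonal joining the top and bottom vertices have slopes of opposite signs. This happens exactly when the rectangle is a hinge. Therefore $t(f)=t(\Phi,\Gamma)\leq4\vol(M_f)/v_3$.
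\end{proof}

\section{Hinges of a typical periodic orbit}\label{s.typical}
From now on $\Phi$ is a smooth transitive Anosov flow, of topological entropy $h$. We write $t(\gamma)$ for $t(\Phi,\{\gamma\})$. In this section we explain how to read hinges in the code of $\gamma$, and we show that a random code of length $N$ displays a number of them proportional to $N$.

\subsection{From words to hinges}
Take a Markov partition of $\Phi$ by transverse rectangles (see \cite{Ratner} and \cite[Sections 2 and 3]{Ia}). Its geometric type determines a strongly connected directed graph. The vertices are the rectangles, and there is one edge for each strip carried from one rectangle to another by the first return map. Keeping only the rectangles of one cyclic class, we may assume that the graph is aperiodic.

We call the edges \emph{letters} and the directed paths \emph{words}. The points whose future follows a word $u$ form a vertical subrectangle of the initial rectangle of $u$, the \emph{column} of $u$. Those whose past follows $u$ form a horizontal subrectangle of its final rectangle, the \emph{row} of $u$.

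Only finitely many periodic orbits meet the boundary of a rectangle, and we disregard them. Any other periodic orbit $\gamma$ is coded by a cyclic word $W$. Its intersections with the column of $u$ are interior points, and they correspond bijectively to the occurrences of $u$ in $W$.

Fix $k$ such that at least four words of length $k$ start, and at least four end, at each vertex. For every word $u$, choose distinct words $a_1,\dots,a_4$ and distinct words $b_1,\dots,b_4$, all of length $k$, such that:
\begin{itemize}
\item each $u^{(i)}:=a_iub_i$ is a word;
\item the columns of $ub_1,ub_2,ub_3,ub_4$ are ordered from left to right;
\item the rows of $a_3,a_1,a_4,a_2$ are ordered from bottom to top.
\end{itemize}

\begin{defi}
A word $u$ is \emph{hinged} in a linear or cyclic string of letters if it occurs exactly four times in that string, once as the middle part of each $u^{(i)}$.
\end{defi}

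\begin{lemm}\label{l.words}
At most $k^2t(\gamma)$ words are hinged in the cyclic word coding $\gamma$.
\end{lemm}
\begin{proof}
Let $u$ be hinged. Lift its column to the universal cover and project it to $\Pl$. We get a rectangle containing exactly four lifts of $\gamma$. By the choice of the $a_i$ and $b_i$, the smallest subrectangle containing these four points is a hinge. It remains to show that at most $k^2$ words give hinges in the orbit of a given hinge $R$.

Fix a marked point of $R$. It is an orbit of the lifted flow, which crosses a sequence of lifted Markov rectangles. Let $(R_j)_{j\in\mathbb{Z}}$ be their projections to $\Pl$. For $p<q$, the Markov property says that $R_p\cap R_q$ is a column of $R_p$ and a row of $R_q$. So the widths of the $R_j$ are nested and non-increasing, while their heights are nested and non-decreasing. Consequently $J=\{j: R\subset R_j\}$ is an interval.

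Suppose that $u$ gives a translate of $R$. Then $u$ is the itinerary of our marked point between two indices $p,q\in J$. The four marked points of $R$ lie in the interiors of different rows $a_i$ and of different columns $ub_i$. Hence $p-k\notin J$ and $q+k\notin J$. This leaves at most $k$ values for $p$ and $k$ values for $q$.
\end{proof}

\subsection{Counting hinged words}
The flow is a factor of the suspension of the edge shift of our graph by a positive H\"older roof function $r$, and $-hr$ has pressure zero \cite{Bo2}. Let $\mu$ be the Gibbs measure of $-hr$. We write $\mu[u]$ for the measure of the cylinder of $u$. By the Gibbs property \cite{Bo3}, there exist $D>1$, $\rho\in(0,1)$ and $g\in\mathbb{N}$ such that:
\begin{enumerate}
\item[(G1)] $\mu[u]\leq D\rho^{|u|}$, and adding a letter at either end of a word divides its measure by at most $D$.
\item[(G2)] Let $E,E'$ be events such that the coordinates on which $E$ depends precede those on which $E'$ depends. Then $\mu(E\cap E')\leq D\mu(E)\mu(E')$. If there is a gap of at least $g$ between them, then also $\mu(E\cap E')\geq D^{-1}\mu(E)\mu(E')$.
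\item[(G3)] $\mu[W]\geq D^{-1}\exp(-h\ell(\gamma))$ if $W$ is one period of the code of $\gamma$.
\end{enumerate}

We will need the following case of the concentration inequality of Chazottes and Gou\"ezel for Gibbs measures on mixing subshifts of finite type.

\begin{theorem}[{\cite[Section 3]{CG}}]\label{t.conc}
There exists $D'>0$ with the following property. Let $Z$ be a real function of strings of $N$ letters that changes by at most $b$ when one letter is changed. Evaluate $Z$ on $N$ consecutive letters of a $\mu$-random sequence. Then for every $\lambda>0$,
$$\mu\big(|Z-\mathbb{E}Z|\geq \lambda\big)\leq2\exp\Big(-\frac{\lambda^2}{D'Nb^2}\Big).$$
\end{theorem}

\begin{prop}\label{p.random}
There exists $\kappa_0>0$ such that for all large $N$ there is a set $\mathcal{B}_N$ of words of length $N$ with the following properties:
\begin{enumerate}
\item its total measure is at most $\exp(-\kappa_0N/\log^2N)$;
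\item if a word of length $N$ outside $\mathcal{B}_N$ is one period of the code of a primitive periodic orbit $\gamma$, then $t(\gamma)\geq\kappa_0N$.
\end{enumerate}
\end{prop}
\begin{proof}
Set $\theta=1/(4D^7)$.

\smallskip
\textit{The choice of test words.}
Consider the words $u$ such that $\mu[u]\leq\theta/N$ and such that no proper prefix of $u$ satisfies this inequality. Their cylinders partition the shift. By (G1) they satisfy $\mu[u]\geq\theta/(DN)$, and their lengths lie between two fixed positive multiples of $\log N$. Let $\mathcal{U}$ be the set of those $u$ that have no period $p\leq|u|/2$.

A word of length $m$ and period $p\leq m/2$ is determined by its first $p$ letters. By (G1) and (G2), the total measure of these words, for given $m$ and $p$, is at most $D^2\rho^{m/2}$. The total measure of the discarded words therefore tends to $0$ as $N\to\infty$. For large $N$ it follows that
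\begin{equation}\label{eq.many}
|\mathcal{U}|\geq N/(2\theta).
\end{equation}

\smallskip
\textit{A test word is hinged with definite probability.}
Fix $u\in\mathcal{U}$. Take $j=(j_1,\dots,j_4)$ with $(2i-1)N/10\leq j_i\leq 2iN/10$. Let $E_j$ be the event that $u^{(i)}$ occurs at position $j_i$ for $i=1,\dots,4$. For large $N$ these four blocks are more than $N/20$ apart. Hence
\begin{equation}\label{eq.four}
\mu(E_j)\geq D^{-3}\prod_{i=1}^4\mu[u^{(i)}]\geq D^{-8k-7}(\theta/N)^4.
\end{equation}

We now bound the probability, conditional on $E_j$, that $u$ occurs a fifth time among the first $N$ letters. Consider first an occurrence at a given position disjoint from the four blocks. By (G2) and the first inequality of \eqref{eq.four}, its conditional probability is at most $D^7\mu[u]$. These positions contribute at most $D^7\theta=1/4$ in total.

A fifth occurrence that meets a block is shifted by more than $|u|/2$ from the middle part of that block, since $u$ has no short period. It therefore prescribes at least $|u|/2-k$ consecutive letters outside the four blocks. Its conditional probability is at most $D^8\rho^{|u|/2-k}$. There are $O(\log N)$ such positions, so their total contribution tends to $0$.

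For large $N$, the word $u$ is thus hinged with conditional probability at least $1/2$. The events ``$E_j$ holds and $u$ is hinged'' are pairwise disjoint, and there are at least $(N/20)^4$ values of $j$. By \eqref{eq.four}, the probability that $u$ is hinged is bounded below by a positive constant independent of $u$ and $N$.

\smallskip
\textit{Concentration.}
For a string of $N$ letters, let $Z$ be the number of words of $\mathcal{U}$ that are hinged in it. By \eqref{eq.many} and the previous step, $\mathbb{E}Z\geq2\kappa_1N$ for some fixed $\kappa_1>0$.

No word of $\mathcal{U}$ is a prefix of another, so at most one of them starts at any position. If changing a letter changes whether $u$ is hinged, then $u$ occurs, before or after the change, within $O(\log N)$ positions of that letter. Hence $Z$ changes by $O(\log N)$. Let $\mathcal{B}_N$ be the set of words with $Z<\kappa_1N$. Theorem \ref{t.conc} gives (1).

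Closing a word into a cyclic word creates $O(\log N)$ new occurrences of words of $\mathcal{U}$. For a word as in (2), at least $\kappa_1N-O(\log N)$ words therefore remain hinged. Lemma \ref{l.words} gives (2), after decreasing $\kappa_0$ if necessary.
\end{proof}

\section{Proof of Theorems C and D}\label{s.CD}
The lower bound will follow from Theorem A and Proposition \ref{p.random}. We first deal with hyperbolicity and with the upper bound, which rest on known tools.

\begin{lemm}\label{l.hyperbolic}
There exists $\eta>0$ such that every $\eta$-dense finite union of periodic orbits kills the perfect fits. Its complement is therefore hyperbolic.
\end{lemm}
\begin{proof}
By the local product structure and the compactness of $M$, there exist $\delta,\eta>0$ with the following property. In the universal cover, a strong stable segment and a strong unstable segment of length $\delta$ with a common endpoint span a rectangle of $\Pl$, whose interior contains the projection of a ball of radius $\eta$.

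Take a perfect fit rectangle, and let $o$ be the corner opposite to the missing one. The two sides starting at $o$ lift to strong segments starting at any chosen point of the orbit $o$. As this point moves along the orbit, one length goes from $0$ to $\infty$ and the other from $\infty$ to $0$. Choose it so that the two lengths are equal. They exceed $\delta$, since otherwise the two remaining sides would meet. The interior of the perfect fit rectangle thus contains the projection of a ball of radius $\eta$. The last assertion follows from Section \ref{ss.veering}.
\end{proof}

For geodesic flows, the next lemma is the result of \cite{BePS}.

\begin{lemm}\label{l.upper}
There exists $K_0$ such that $\|M-\Gamma\|\leq K_0\sum_{\gamma\in\Gamma}\ell(\gamma)$ for every non-empty finite set $\Gamma$ of periodic orbits.
\end{lemm}
\begin{proof}
By \cite{Fried}, the flow has a Birkhoff section $\Sigma$ that becomes a global cross-section after blowing up the set $\Gamma_0$ of its boundary orbits. Its return time is bounded below by some $\tau>0$. Its return map is pseudo-Anosov, of dilatation $\lambda$.

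The manifold $M-(\Gamma\cup\Gamma_0)$ is therefore a pseudo-Anosov mapping torus of dilatation $\lambda$. The Euler characteristic $\chi$ of its fiber satisfies $|\chi|\leq|\chi(\Sigma)|+\tau^{-1}\sum_{\gamma\in\Gamma}\ell(\gamma)$. By the theorem of Kojima and McShane \cite{KM}, its volume is at most $3\pi|\chi|\log\lambda$. We conclude because $M-\Gamma$ is a Dehn filling of this manifold and the periods are bounded away from zero.
\end{proof}

\begin{proof}[Proof of Theorem C]
Choose $m$ such that any periodic orbit whose code contains all the words of length $m$ is $\eta$-dense. Apply Theorem \ref{t.conc} to the number of occurrences of each such word. It shows that the words of length $N$ that miss one of them have exponentially small total measure. We add these words to $\mathcal{B}_N$. Proposition \ref{p.random} remains true with a smaller $\kappa_0$.

Let $\gamma$ have period in $(T/2,T]$, with $T$ large. The length $N$ of its code satisfies
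$$\frac{T}{2\max r}\leq\frac{\ell(\gamma)}{\max r}\leq N\leq\frac{T}{\min r}.$$
Choose one period $W$ of this code. If $W\notin\mathcal{B}_N$, then $M-\gamma$ is hyperbolic by Lemma \ref{l.hyperbolic}. Moreover, Proposition \ref{p.random}, Theorem A and Lemma \ref{l.upper} give
$$\frac{v_3\kappa_0}{4\max r}\,\ell(\gamma)\leq\frac{v_3}{4}\,t(\gamma)\leq\vol(M-\gamma)\leq v_3K_0\,\ell(\gamma).$$

It remains to count the other orbits. By (G3), for each $N$, at most $D\exp(hT-\kappa_0N/\log^2N)$ orbits of period at most $T$ have their word in $\mathcal{B}_N$. There are $O(T)$ values of $N$ to consider, all comparable to $T$. Again by (G3), there are $O(T\exp(hT/2))$ orbits of period at most $T/2$. On the other hand, the number of orbits of period at most $T$ is bounded below by a positive multiple of $\exp(hT)/T$ \cite{Bo1}. The proportion of exceptions is therefore at most $\exp(-\kappa T/\log^2T)$ for some $\kappa>0$.
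\end{proof}

\begin{proof}[Proof of Theorem D]
The geodesic flow is a transitive Anosov flow, so Theorem C applies to $T^1S$. Let $\gamma$ be one of the non-exceptional orbits in the previous proof, and let $\bar\gamma$ be the same geodesic with the opposite orientation. The complement of the canonical lift in the projective tangent bundle is doubly covered by $T^1S-(\gamma\cup\bar\gamma)$. This cover is hyperbolic by Lemma \ref{l.hyperbolic}, hence so is the quotient. Finally,
$$\|T^1S-\gamma\|\leq\|T^1S-(\gamma\cup\bar\gamma)\|\leq2K_0\,\ell(\gamma),$$
and passing to the quotient divides the volume by $2$.
\end{proof}

\end{document}
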